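\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage{geometry}
\allowdisplaybreaks
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Collapsing Shells in a Keller--Segel System]{Rate, Profile and Stability of Infinite-time Blowup in a Three-dimensional Keller--Segel System with Density-suppressed Motility}
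\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Neumann problem for $\partial_tu=\Delta(ue^{-v})$, $\tau\partial_tv=\Delta v-v+u$, $\tau\ge0$, in a bounded domain of $\R^3$. Solutions may blow up in infinite time, and a slightly super-linear degradation is known to prevent this. Here we determine how the blowup takes place. For an open set of initial data, which is dense in $L^1$, the whole mass $m$ collapses to a single point on an ellipsoidal shell whose diameter is of order $1/\log t$, and $\|v(t)\|_\infty\sim\log t$. No symmetry is assumed, and every ellipsoid occurs. In a ball, every radial solution along which $\int e^v$ is unbounded is of this type. Its density has a $\operatorname{sech}^2$ profile across the shell, and $\|u(t)\|_\infty\sim4\pi^2m^{-2}(\log t)^4$. The proof identifies the blowup with the extinction of a Hele-Shaw bubble.
\end{abstract}

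\maketitle

\section{Introduction}
This paper is concerned with the initial-boundary value problem
\begin{subequations}\label{ks}
\begin{align}
&\partial_tu=\Delta(ue^{-v}),&(t,x)&\in(0,\infty)\times\Omega,\label{ks1}\\
&\tau\partial_tv=\Delta v-v+u,&(t,x)&\in(0,\infty)\times\Omega,\label{ks2}\\
&\nabla u\cdot\mathbf n=\nabla v\cdot\mathbf n=0,&(t,x)&\in(0,\infty)\times\partial\Omega,\\
&(u,\tau v)(0)=(u^{in},\tau v^{in}),&x&\in\Omega,
\end{align}
\end{subequations}
where $\Omega\subset\R^3$ is a bounded domain with smooth boundary and $\tau\ge0$. Cells of density $u$ secrete a signal $v$ which slows them down. This is the local sensing case of the Keller--Segel model \cite{KeSe}. Systems of this form, with a logistic term added, were used in \cite{Fu} to explain stripes in bacterial colonies.

Solutions of \eqref{ks} conserve the mass $m=\int_\Omega u\,\rd x$ and dissipate
\[
\mF(u,v)=\int_\Omega\Big(u\log u-uv+\frac12|\nabla v|^2+\frac12v^2\Big)\rd x ,
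\]
which is also the entropy of the minimal Keller--Segel system. The latter has solutions that explode in finite time \cite{Win}. For \eqref{ks}, all classical solutions are global in every dimension \cite{FJ20,FJ21,JL,FS,JLZ}, and the explosion is postponed to $t=\infty$. Unbounded solutions were found in the plane for large mass \cite{FJ20,FJ21,JW,BLT}, and by Fujie and Senba \cite{FS} in balls of dimension at least three for any mass.

This infinite-time blowup is easily destroyed. Xiao and Jiang \cite{XJ} proved that in dimensions two and three all solutions become bounded once a term $-uf(u)$ is added to \eqref{ks1}, where $f(s)$ tends to infinity at most logarithmically. Related results for general motilities and for indirect signal production are in \cite{LJ,SJ}.

\medskip
Much less is known about the phenomenon that these results prevent. The unbounded solutions of \cite{FS} are obtained by contradiction from the entropy, and the conclusion is only that $\limsup_{t\to\infty}(\|u\|_\infty+\|v\|_\infty)=\infty$. For radial solutions in a planar disk, Soga \cite{Soga} established the formation of a Dirac singularity and studied its weight. In three dimensions we know of no result on how fast an unbounded solution grows, how much mass aggregates, what the aggregate looks like, or whether its shape is stable.

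The purpose of this paper is to answer these four questions for an open set of initial data in an arbitrary domain, and for all radial data of sufficiently low entropy in a ball. We find that all the cells gather on a thin closed surface, which shrinks to a point at a logarithmic rate. A radial collapse of this kind, in finite time, is known for the parabolic-elliptic minimal Keller--Segel system \cite{HMV}. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} constructed it rigorously and proved its stability among radial solutions. For \eqref{ks} the shell turns out to be stable without any symmetry, provided that the sphere is allowed to become an ellipsoid.

\medskip
We first fix some notation. We write $\|\cdot\|_p$ for the $L^p$-norm. Initial data are taken from
\[
\mX=\big\{(u^{in},v^{in})\in W^{1,4}(\Omega)^2:\ u^{in}\ge0,\ u^{in}\not\equiv0,\ v^{in}>0\text{ in }\bar\Omega\big\},
\]
with the topology of $W^{1,4}(\Omega)^2$. Let $\mA=I-\Delta$ with Neumann boundary condition. When $\tau=0$, it is understood that $v^{in}=\mA^{-1}u^{in}$. We denote by $\mN f=(4\pi|\cdot|)^{-1}*f$ the Newtonian potential, and we put $Q_M(\xi)=\frac12\xi\cdot M\xi$. An \emph{ellipsoid} is a set $\mE=\{Q_M\le1\}$ with $M$ symmetric and positive definite. Its capacitary potential $h_\mE$ is the continuous function which equals $1$ on $\mE$, is harmonic outside $\mE$, and vanishes at infinity. The equilibrium measure $-\Delta h_\mE$ is carried by the surface $\partial\mE$, and its total mass is the capacity $\operatorname{cap}\mE$. A ball of radius $r$ has capacity $4\pi r$.

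\medskip
Our first result requires no symmetry of the domain or of the data.

\begin{theorem}\label{Th1}
Let $\tau\ge0$. There is an open set $\mO\subset\mX$ with the following properties.

\textup{(i)} For each datum in $\mO$ there are a point $x_*\in\Omega$ and an ellipsoid $\mE$ with $\operatorname{cap}\mE=m$ such that, as $t\to\infty$,
\begin{gather}
\sup_{x\in\Omega}\Big|\frac{v(t,x)}{\log t}-h_\mE\big((x-x_*)\log t\big)\Big|\longrightarrow0,\label{vlim}\\
\frac1{(\log t)^3}\,u\Big(t,x_*+\frac{\cdot}{\log t}\Big)\rightharpoonup-\Delta h_\mE\quad\text{narrowly as measures.}\label{ulim}
\end{gather}
In particular, $\|v(t)\|_\infty/\log t\to1$ and $u(t)\rightharpoonup m\delta_{x_*}$. The pair $(x_*,\mE)$ depends continuously on the datum.

\textup{(ii)} Let $(u^b,v^b)\in\mX$ and $x_0\in\Omega$. Let $0\le\phi\in C_c^\infty(\R^3)$ be such that $\mN\phi$ attains its maximum only at $0$ and $M=-D^2\mN\phi(0)$ is positive definite. Put $\phi_\nu=\nu^{-3}\phi((\cdot-x_0)/\nu)$. Then
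\[
(u^b+\phi_\nu,\ v^b+\mA^{-1}\phi_\nu)\in\mO\qquad\text{for all small }\nu>0 .
\]
As $\nu\to0$, $x_*$ tends to $x_0$ and $\mE$ tends to a dilate of $\{Q_M\le1\}$.

\textup{(iii)} Every pair consisting of a point $x_*\in\Omega$ and an ellipsoid $\mE$ occurs in \textup{(i)}.
\end{theorem}

Any nonzero, radially non-increasing $\phi$ is admissible in (ii), however small its mass. Hence $\mO$ is dense in $\mX$ for the $L^1$-norm: an arbitrarily light seed captures the entire population if it is sufficiently concentrated.

For radial solutions we characterize the collapse and resolve the structure of the shell.

\begin{theorem}\label{Th2}
Let $\tau\ge0$ and $\Omega=B_\ell(0)$, and let $(u^{in},v^{in})\in\mX$ be radially symmetric. Then $(u^{in},v^{in})\in\mO$ if and only if
\begin{equation}\label{crit}
\sup_{t\ge0}\int_\Omega e^{v}\,\rd x=\infty .
\end{equation}
This is the case whenever $\mF(u^{in},v^{in})\le-C_*$, where $C_*$ depends only on $m$, $\tau$ and $\ell$. Under \eqref{crit} there is $r_*(t)\sim m/(4\pi\log t)$ such that, uniformly in $x\in\Omega$ as $t\to\infty$,
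\begin{equation}\label{prof}
u(t,x)=\frac{4\pi^2(\log t)^4}{m^2}\Big[\operatorname{sech}^2\Big(\frac{2\pi(\log t)^2}{m}\big(|x|-r_*(t)\big)\Big)+o(1)\Big].
\end{equation}
In particular, $\|u(t)\|_\infty\sim4\pi^2m^{-2}(\log t)^4$.
\end{theorem}

\begin{remark}
Since $\mO$ is open, the collapse of each solution in Theorem \ref{Th2} persists under non-radial perturbations. We do not classify all unbounded solutions. In particular, we do not treat concentration at the boundary, or unbounded radial solutions for which \eqref{crit} fails. The pointwise profile of $u$ is proved only in the radial case.
\end{remark}

The main difficulty is that the motility degenerates on the aggregate, where two length scales, $(\log t)^{-1}$ and $(\log t)^{-2}$, interact. Our starting point is the key identity of Fujie and Jiang \cite{FJ20,FJ21}. A version of it shows that $v=y+\Lambda(t)+O(1)$, where $y$ is decreasing in time. If $\theta=\int_\Omega e^y\,\rd x$ is taken as a reversed time variable, then $\zeta=e^y$ solves a logarithmic diffusion equation with a rough weight, and $t=\infty$ becomes its extinction time. A similar change of time is familiar for equations of normalized Ricci flow type \cite{KaSu}.

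A plateau of $\zeta$ of radius $R$, which we call the core, is used up in a time of order $R^3$, whereas diffusion needs a time $R^2$ to cross it. The core is therefore frozen while its boundary, which carries the cells, retreats like that of a contracting Hele-Shaw bubble. Integration in time, as in the classical Baiocchi transform, leads to an approximate obstacle problem. The role of ellipsoids for Hele-Shaw bubbles is well known \cite{DF,EE,MKR}. Here, however, the obstacle is generated by the solution itself and has to be controlled through infinitely many scales. We do so by bounding the changes of its Hessian by the increments of the mean values of $1/\zeta$, which telescope. The profile \eqref{prof} follows from a comparison argument in a Lagrangian variable.

\medskip
The paper is organized as follows. Section 2 collects preliminary results. In Section 3 we derive the logarithmic diffusion equation and its Hele-Shaw limit. Theorem \ref{Th1} is proved in Section 4, and Theorem \ref{Th2} in Section 5.

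\section{Preliminaries}
Global existence in the following statement is proved in \cite{JL} for $\tau=0$ and in \cite{FS,JLZ} for $\tau>0$. Continuous dependence is part of the local theory \cite{Amann}, and the entropy inequality can be found in \cite{FJ20,FJ21,JW}.

\begin{proposition}\label{prop0}
For each datum in $\mX$, problem \eqref{ks} has a unique global non-negative classical solution in $C([0,\infty);W^{1,4}(\Omega)^2)$. At each time it depends continuously on the datum. Its mass is conserved, $u>0$ for $t>0$, and
\begin{equation}\label{ener}
\mF(u,v)(t)+\tau\int_0^t\|\partial_tv\|_2^2\,\rd s\le\mF(u^{in},v^{in}).
\end{equation}
\end{proposition}

By Jensen's inequality,
\begin{equation}\label{jensen}
\mF(u,v)\ge m\log m-m\log\int_\Omega e^v\,\rd x .
\end{equation}

We write $\bar f$ for the mean of $f$ over $\Omega$, and $\mG f$ for the solution with mean zero of the Neumann problem $-\Delta\mG f=f-\bar f$. The kernel of $\mG$ satisfies $-C\le G(x,x')\le C|x-x'|^{-1}$. Moreover, $G(\cdot,x')-(4\pi|\cdot-x'|)^{-1}$ is bounded in $C^1(\bar\Omega)$, locally uniformly in $x'\in\Omega$. Densities on $\Omega$ are extended by zero. By rearrangement,
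\begin{equation}\label{pot}
\|\mN f\|_\infty\le\tfrac15\|f\|_1^{2/3}\|f\|_\infty^{1/3}.
\end{equation}

We introduce the auxiliary functions
\[
w=\mA^{-1}u,\qquad U=\mG u,\qquad\eta=v-w,\qquad\psi=v-U .
\]
Unless stated otherwise, positive constants $c,C$ depend only on $\Omega$, $\tau$, a compact set $\Omega_0\subset\Omega$, and a number $K_0$ such that
\begin{equation}\label{K0}
K_0^{-1}\le m\le K_0,\qquad\|\eta(0)\|_\infty\le K_0,\qquad\mF(u^{in},v^{in})\le K_0 .
\end{equation}
The same dependence is allowed for the thresholds in the statements below.

If $\tau=0$ then $\eta=0$. If $\tau>0$, we put $\mL=\tau\partial_t+\mA$. For $K\ge0$ we let $g_K$ solve $\mL g_K=u\min\{e^{-v},e^{-K}\}$ with $g_K(0)=0$. The next lemma is a variant of the comparison arguments in \cite{FJ21,JLZ,XJ}; for decompositions like \eqref{dec}, see \cite{JL2,SJ}.

\begin{lemma}\label{lpsi}
We have $\|w-U\|_{C^{1/2}(\bar\Omega)}\le C(\Omega)m$. If $\tau>0$, then $0\le g_K\le(K+1)e^{-K}$ and
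\begin{equation}\label{dec}
\eta=e^{-t\mA/\tau}\eta(0)+\tau(g_0-\mA^{-1}g_0),\qquad\|\eta\|_\infty\le C\tau\|\partial_tv\|_2 .
\end{equation}
In particular, $\|\psi\|_\infty\le C$ and $\limsup_{t\to\infty}\|\psi\|_\infty\le C(\Omega)m+\tau$.
\end{lemma}

\begin{proof}
We have $w-U=\bar u-\mG w$ and $\|w\|_2\le C(\Omega)m$. The first claim follows from $H^2\hookrightarrow C^{1/2}$. The same embedding and $\mA\eta=-\tau\partial_tv$ give the inequality in \eqref{dec}. Applying $\mA^{-1}$ to \eqref{ks1} yields $\partial_tw+ue^{-v}=\mA^{-1}[ue^{-v}]$. Hence $\mL\eta=\tau(ue^{-v}-\mA^{-1}[ue^{-v}])$, which proves the identity in \eqref{dec}.

The function $\Gamma(s)=\int_0^s\min\{e^{-r},e^{-K}\}\,\rd r$ is concave and bounded by $(K+1)e^{-K}$. In the weak sense,
\[
\mL\Gamma(v)=\Gamma'(v)u+\Gamma(v)-v\Gamma'(v)-\Gamma''(v)|\nabla v|^2\ge\mL g_K .
\]
The comparison principle gives $0\le g_K\le\Gamma(v)$.
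\end{proof}

Finally, let $\mH$ be the set of symmetric positive definite $3\times3$ matrices of trace one.

\begin{lemma}\label{lell}
There is a homeomorphism $H\mapsto E_H$ from $\mH$ onto the set of ellipsoids of unit volume such that, with $c_H=\mN\one_{E_H}(0)$ and some $c=c(H)>0$,
\begin{equation}\label{ell}
c\min\{|\xi|^2,1\}\le c_H-\mN\one_{E_H}(\xi)\le Q_H(\xi)\quad\text{in }\R^3,
\end{equation}
with equality on the right for $\xi\in E_H$. If $f\ge0$ is bounded and compactly supported, $\int f=\kappa>0$, and $\mN f+Q_H$ equals its minimum a.e.\ on $\{f>0\}$, then $f=\one_{\kappa^{1/3}E_H}$.
\end{lemma}

\begin{proof}
It is classical that the potential of an ellipsoid equals a constant minus $Q_H$ inside it, with $H\in\mH$ depending continuously on the ellipsoid. Every $H\in\mH$ occurs, and the right inequality in \eqref{ell} holds; see \cite[(5.4)]{DF} and \cite{EW}. The left inequality follows from the maximum principle outside $E_H$.

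By scaling, $f_0=\one_{\kappa^{1/3}E_H}$ has the properties assumed of $f$. Hence $\int(\mN f+Q_H)(f-f_0)\le0$ and $\int(\mN f_0+Q_H)(f_0-f)\le0$. Adding these gives $\int|\nabla\mN(f-f_0)|^2\le0$, so that $f=f_0$. In particular $H$ determines $E_H$, and the bijection is a homeomorphism by invariance of domain.
\end{proof}

\section{A logarithmic diffusion equation and its Hele-Shaw limit}

\subsection{Change of time}
By \eqref{ks1}, $\partial_tU=\overline{ue^{-v}}-ue^{-v}$. Let $\Lambda(t)$ be any primitive of $\overline{ue^{-v}}$, and set
\[
y=U-\Lambda,\qquad\zeta=e^y,\qquad\theta(t)=\int_\Omega\zeta\,\rd x .
\]
Adding a constant to $\Lambda$ multiplies $\zeta$ and $\theta$ by the same factor. We call the choice of this constant a \emph{normalization}. Since $\partial_ty=-ue^{-v}$, we have $\partial_t\zeta=-e^{-\Lambda-\psi}u$. By Lemma \ref{lpsi},
\begin{equation}\label{clock}
ce^{-\Lambda}\le-\frac{\rd\theta}{\rd t}\le Ce^{-\Lambda}.
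\end{equation}
Thus $e^{-\Lambda}$ is integrable and $\Lambda\nearrow\infty$. As $y$ is bounded from above and $U$ is bounded in $L^1(\Omega)$, it follows that $\zeta\searrow0$ a.e.\ and $\theta\searrow0$.

From now on we use $\theta\in(0,\theta(0)]$ as the time variable, so that \emph{late times correspond to small $\theta$}. Then
\begin{equation}\label{log}
\partial_\theta\zeta=\frac bm\,u,\qquad u=\bar u-\Delta\log\zeta,\qquad b=\frac{me^{-\psi}}{\int_\Omega e^{-\psi}u\,\rd x}\in[c,C].
\end{equation}
In particular, $y$ is increasing in $\theta$. We put
\[
R=\theta^{1/3},\qquad Z(\theta)=\mN\zeta(\theta),\qquad Z(0)=0,\qquad\mu(\theta,x_0)=\frac1\theta\int_\Omega|x-x_0|\,\zeta(\theta)\,\rd x .
\]
The following lemma shows that the weight $b$ is negligible whenever $\zeta$ is concentrated.

\begin{lemma}\label{lkey}
Let $x_0\in\Omega_0$, $y(\theta)\le1$ and $\mu=\mu(\theta,x_0)$. Then $R\le C\mu$, and for $0\le\theta'<\theta$,
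\begin{equation}\label{key}
\Big\|Z(\theta)-Z(\theta')-\frac1m\int_{\theta'}^\theta(\Lambda+y)\,\rd\vartheta\Big\|_{L^\infty(\Omega)}\le CR^2\mu^{2/9}.
\end{equation}
\end{lemma}

\begin{proof}
At least half of the mass of $\zeta(\theta)$ lies in $B_{2\mu}(x_0)$, and $\zeta(\theta)\le e$. Hence $R\le C\mu$.

Let $t$ be the time corresponding to $\theta$, and let $I=\int_\Omega e^{U(t)}\rd x=\theta e^{\Lambda(t)}\ge|\Omega|$. Since $U\ge-C$, we have $\mu I=\int_\Omega|x-x_0|e^U\rd x\ge c$. Put $D(s)=\tau\int_0^s\|\partial_tv\|_2^2$. By \eqref{ener}, \eqref{jensen} and the monotonicity of $\theta(\cdot)$,
\[
D(s)\le C+m\log I+m\big(\Lambda(s)-\Lambda(t)\big)\qquad\text{for }s\ge t .
\]
Using \eqref{dec}, \eqref{clock} and an integration by parts, we get
\[
\int_0^\theta\|\eta\|_\infty^2\,\rd\vartheta\le C\int_t^\infty e^{-\Lambda}D'\,\rd s\le C\int_t^\infty De^{-\Lambda}\Lambda'\,\rd s\le C\theta\,\frac{1+|\log I|}{I}\le C\theta\mu^{2/3}.
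\]
Next, $|b(x)-1|\le C\int_\Omega|\psi(x)-\psi(x')|u(x')\,\rd x'$. Lemma \ref{lpsi} therefore yields
\[
\int_\Omega|b-1|u\,\rd x\le C\int_\Omega|x-x_0|^{1/2}u\,\rd x+C\|\eta\|_\infty .
\]
By \eqref{log}, $\int_0^\theta u\,\rd\vartheta\le C\zeta(\theta)$. Thus $f_1=\frac1m\int_{\theta'}^\theta(b-1)u\,\rd\vartheta$ satisfies $\|f_1\|_\infty\le C$ and, by the Cauchy--Schwarz inequality, $\|f_1\|_1\le C\theta\mu^{1/3}$.

Let $f=\zeta(\theta)-\zeta(\theta')$. Then $\mG f=\frac1m\int_{\theta'}^\theta U\,\rd\vartheta+\mG f_1$, and $\|\mG f_1\|_\infty\le CR^2\mu^{2/9}$ by \eqref{pot}. Finally, the mass of $f$ outside a fixed compact neighborhood of $\Omega_0$ is at most $C\mu\theta$. Hence $|\mG f-\mN f|\le C\theta+C(\mu\theta)^{2/3}\le CR^2\mu^{2/9}$ in $\Omega$, and \eqref{key} follows.
\end{proof}

\subsection{Formation of an ellipsoid}
For $H\in\mH$, we measure the distance of $\zeta(\theta)$ from a small ellipsoidal core centered at $x_0$ by
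\begin{align*}
\mD_H(\theta,x_0)={}&\int_{\R^3}(1+|\xi|)\,\big|\zeta(\theta,x_0+R\xi)-\one_{E_H}(\xi)\big|\,\rd\xi\\
&+\theta+\max_{\bar\Omega}y_+(\theta)+\max_{x_0+\frac12RE_H}|y(\theta)| .
\end{align*}
We now show that a non-degenerate maximum of $Z$ produces such a core at a later time.

\begin{lemma}\label{lstep}
For $H\in\mH$ and $\delta>0$ there is $\ve>0$ with the following property. Let $x_0\in\Omega_0$, $\lambda\in(0,\frac12]$, $z_0\in\R$, and put
\[
\theta'=\lambda^3\theta,\qquad R'=\lambda R,\qquad V(\xi)=\frac{z_0-Z(\theta,x_0+R'\xi)}{R'^2}.
\]
Assume that
\begin{itemize}
\item[(a)] $\mu(\theta,x_0)\le\ve\lambda^9$;
\item[(b)] $y(\theta)\le\ve$ in $\Omega$, and $y(\theta)\ge-\ve$ in $x_0+R'E_H$;
\item[(c)] $|\min\{V,1\}-\min\{Q_H,1\}|\le\ve$ in $\R^3$.
\end{itemize}
Then $\mD_H(\theta',x_0)\le\delta$, and $y(\theta')\le-2$ outside $x_0+R'\{Q_H\le1\}$.
\end{lemma}

\begin{proof}
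Consider a sequence of solutions obeying \eqref{K0}, and of parameters, for which (a)--(c) hold with $\ve\to0$. It suffices to show that, along a subsequence, $\mD_H(\theta',x_0)\to0$ and the last assertion holds. By Lemma \ref{lkey} and (a), $R\le C\ve\lambda^9$. Hence $R\to0$, $R'\ge R^{10/9}$, and
\[
\omega:=\frac{\theta}{mR'^2}=\frac{R}{m\lambda^2}\le CR^{7/9}.
\]
Fix $\kappa\in\{\frac12,1\}$. On the rescaled domain, which exhausts $\R^3$, define
\[
f(\xi)=\zeta(\kappa\theta',x_0+R'\xi),\qquad P(\xi)=\frac1{mR'^2}\int_{\kappa\theta'}^\theta\big(-\ve-y(\vartheta,x_0+R'\xi)\big)_+\rd\vartheta .
\]
Then $\int f=\kappa$ and $f\le e^\ve$. By \eqref{key}, (a) and the monotonicity of $y$, there is a constant $k$ such that, uniformly,
\begin{equation}\label{obst}
\mN f+V=k+P+o(1),\qquad0\le P\le\omega\,(-\ve-\log f)_+ .
\end{equation}

\emph{Step 1: the limit of $f$.} Taking $\xi=0$ in \eqref{obst} and using \eqref{pot}, we find $k\le\frac15+o(1)$. Hence $P\ge\frac14$ on $\{Q_H\ge\frac12\}$, and there $f\le\exp(-cR^{-7/9})$. This gives the last assertion of the lemma. Since the rescaled domain has diameter at most $CR^{-10/9}$, it also gives $\int_{\{Q_H\ge1/2\}}(1+|\xi|)f\to0$.

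On the other hand, $\int_{\{Q_H\le1/2\}}fP\le C\omega\to0$. In particular, $k$ is bounded from below. Along a subsequence, $k\to k_\infty\le\frac15$, $f\rightharpoonup f_\infty$ weakly-$*$ in $L^\infty$, and $\mN f\to\mN f_\infty$ uniformly. The limit has mass $\kappa$ and is supported in $\{Q_H\le\frac12\}$. It satisfies $\mN f_\infty+Q_H\ge k_\infty$, with equality a.e.\ on $\{f_\infty>0\}$. By Lemma \ref{lell}, $f_\infty=\one_{\kappa^{1/3}E_H}$. Since $f\le e^\ve$, the convergence is strong in $L^1((1+|\xi|)\rd\xi)$. For $\kappa=1$, this shows that the first three terms of $\mD_H(\theta',x_0)$ tend to zero. Moreover, by \eqref{obst},
\begin{equation}\label{P0}
P\to0\quad\text{uniformly in }\kappa^{1/3}E_H .
\end{equation}

\emph{Step 2: the pointwise lower bound.} Let $\kappa=\frac12$. Kato's inequality, \eqref{log} and (b) yield
\[
\Delta P\ge\frac1m\int_{\theta'/2}^\theta\one_{\{y<-\ve\}}(u-\bar u)\,\rd\vartheta\ge c\,(e^{-\ve}-f)_+-C\theta\quad\text{in }E_H .
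\]
Let $\gamma\in(0,1]$ satisfy $\theta/\gamma\to0$. By \eqref{obst}, $\Delta P\ge6c\gamma$ in $E_H\cap\{P>\gamma\omega\}$, for a smaller $c$. We apply the maximum principle to $P-c\gamma|\xi-\xi_0|^2$ in $B_r(\xi_0)\cap\{P>\gamma\omega\}$ and obtain
\[
P(\xi_0)>\gamma\omega,\quad B_r(\xi_0)\subset E_H\quad\Longrightarrow\quad\sup_{B_r(\xi_0)}P\ge c\gamma r^2 .
\]
With $\gamma=1$, this and \eqref{P0} show that $P\le\omega$ in $\frac23E_H$. Now fix $\delta'\in(0,1)$ and take $\gamma=\delta'\lambda^3$. Then $\omega/\gamma\to0$, and the same implication gives $P\le\delta'\lambda^3\omega$ in $\frac12E_H$. Finally, $P\ge\frac12\lambda^3\omega(-\ve-y(\theta'))_+$ by monotonicity. Therefore $y(\theta')\ge-\ve-2\delta'$ in $x_0+\frac12R'E_H$. As $\delta'$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Estimates inside the core}
To iterate Lemma \ref{lstep}, we must prevent the errors from accumulating. Fix a radial function $\chi\in C_c^\infty(B_1)$ with $\int\chi=1$ and $\int|\xi|^2\chi=0$, and let $\chi_r=r^{-3}\chi(\cdot/r)$. Given $\theta_0$, $a>0$ and $\lambda\in(0,\frac12]$, we write
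\begin{equation}\label{Hj}
\theta_j=\lambda^{3j}\theta_0,\quad R_j=\theta_j^{1/3},\quad r_j=aR_j,\quad H_j(x)=-D^2\big(Z(\theta_j)*\chi_{r_j/8}\big)(x).
\end{equation}

\begin{lemma}\label{ltrack}
Let $x\in\Omega_0$, $B_{r_0}(x)\subset\Omega$ and $R_0^{2/9}\le\ve_0\le1$. Assume that $y(\theta_0)\le\ve_0$ in $\Omega$, that $y(\theta_0)\ge-\ve_0$ in $B_{r_0}(x)$, and that
\begin{equation}\label{deep}
y(\theta_j)\ge-1\ \text{ in }B_{r_j}(x),\qquad\mu(\theta_j,x)\le LR_j\qquad\text{for }0\le j\le n .
\end{equation}
Then $|y(\theta_n,x)|+|H_n(x)-H_0(x)|\le C\ve_0$, where $C$ depends on $a,\lambda,L$ but not on $n$.
\end{lemma}

\begin{proof}
All balls are centered at $x$, and $j<n$. Where $|y|\le1$, the function $F=e^{-y}+\bar u|\cdot-x|^2$ satisfies
\[
\Delta F=e^{-y}(|\nabla y|^2+u-\bar u)+6\bar u\ge e^{-1}(|\nabla y|^2+u+\bar u)\ge e^{-2}|\Delta\zeta| .
\]
Let $F_j$ be the mean of $F(\theta_j)$ over $B_{r_j/2}$, and let $d_j=r_j^{-1}\int_{B_{r_j/8}}|\Delta\zeta(\theta_j)|$. The mean of $F$ over $\partial B_r$ has derivative $(4\pi r^2)^{-1}\int_{B_r}\Delta F$ with respect to $r$. Since $r_{j+1}\le r_j/2$, the mean of $F(\theta_j)$ over $B_{r_{j+1}/2}$ is at most $F_j-cd_j$.

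For $\vartheta\in[\theta_{j+1},\theta_j]$ we have $|y|\le1$ in $B_{r_{j+1}}$. Testing $u=\bar u-\Delta y$ with a cut-off function gives $\int_{B_{r_{j+1}/2}}u\le Cr_{j+1}$. By \eqref{log}, the mean of $\zeta(\theta_j)-\zeta(\theta_{j+1})$ over $B_{r_{j+1}/2}$ is thus at most $C\theta_jr_{j+1}^{-2}\le CR_j$. Altogether,
\[
F_{j+1}\le F_j-cd_j+CR_j .
\]
Since $F_0\le1+C\ve_0$ and $F_n\ge F(\theta_n,x)\ge e^{-\ve_0}$, summation yields
\begin{equation}\label{dsum}
|y(\theta_n,x)|+\sum_{j<n}d_j\le C\ve_0 .
\end{equation}

The radial function $\chi_\lambda-\chi$ is orthogonal to $1$ and to $|\xi|^2$. By Newton's theorem, applied twice, it equals $\Delta^2\varphi$ for some $\varphi\in C_c^\infty(B_1)$. Since $\Delta^2Z=-\Delta\zeta$ in $\Omega$, we infer that
\[
\big|D^2\big(Z(\theta_j)*(\chi_{r_{j+1}/8}-\chi_{r_j/8})\big)(x)\big|\le Cd_j .
\]
By \eqref{key}, $Z(\theta_j)-Z(\theta_{j+1})$ differs from a constant by at most $CR_j^{2+2/9}$ in $B_{r_{j+1}}$. Therefore $|H_{j+1}(x)-H_j(x)|\le C(d_j+R_j^{2/9})$, and we conclude with \eqref{dsum}.
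\end{proof}

\begin{lemma}\label{lflat}
Let $x_*\in\Omega$, and assume that $\max_{\bar\Omega}y(\theta)\to0$ and $y(\theta,x_*)\to0$ as $\theta\to0$. Let $\vartheta_n,s_n\to0$ be positive, and let $y(\vartheta_n)\ge-K$ in $B_{s_n}(x_*)$ for a fixed $K$. Then $y(\vartheta_n,x_*+s_n\,\cdot)\to0$ locally uniformly in $B_1$.
\end{lemma}

\begin{proof}
On $[-1,0]\times B_1$ consider
\[
f_n(s,\xi)=\max_{\bar\Omega}y(\vartheta_n+s_n^2)-y(\vartheta_n-s_n^2s,\,x_*+s_n\xi).
\]
These functions are non-negative and uniformly bounded, and $f_n(0,0)\to0$. By \eqref{log}, $\partial_sf_n=a_n(\Delta f_n+s_n^2\bar u)$, where $a_n=b/(m\zeta)\in[c,Ce^K]$. We use the Krylov--Safonov estimates \cite{KrSa}, \cite[Chapter VII]{Lie}. The Harnack inequality shows that $f_n\to0$ locally uniformly in $(-1,0)\times B_1$. The interior H\"older estimate extends this convergence to $s=0$.
\end{proof}

\section{Stable collapse without symmetry}
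We define $\mO$ as the set of data in $\mX$ for which there are $x_*\in\Omega$, $H_*\in\mH$ and a normalization such that
\begin{equation}\label{C}
\lim_{\theta\to0}\mD_{H_*}(\theta,x_*)=0 .
\end{equation}
We show that \eqref{C} holds as soon as $\mD_H$ is small at a single time. We then translate \eqref{C} into the original variables.

\subsection{Iteration over scales}
The next lemma serves to verify hypothesis (c).

\begin{lemma}\label{lshape}
Let $H\in\mH$ and $B_a\subset E_H$. There are $\delta_0,c,C>0$, depending only on $H$ and $a$, with the following property. Assume that
\[
0\le f\le e,\qquad\|f-\one_{E_H}\|_1\le\delta\le\delta_0,\qquad|f-1|\le\omega\ \text{ in }B_a .
\]
Then there are $z\in\R$ and $\xi_1\in\R^3$ with $|\xi_1|\le C\delta^{1/3}\le a/8$ such that $W=z-\mN f(\xi_1+\cdot)$ and $H'=-D^2(\mN f*\chi_{a/8})(\xi_1)$ satisfy
\begin{equation}\label{W}
|W-Q_{H'}|\le C(\omega+|\xi|^3)\ \text{ in }B_{a/4},\qquad W\ge c\min\{|\xi|^2,1\}-C\omega\ \text{ in }\R^3 .
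\end{equation}
Consequently, for $H''\in\mH$ and $\lambda\in(0,1)$, the function $V=\lambda^{-2}W(\lambda\,\cdot)$ satisfies
\begin{equation}\label{Vc}
|\min\{V,1\}-\min\{Q_{H''},1\}|\le C(H,a,H'')\big(\lambda+\omega\lambda^{-2}+|H'-H''|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\mN f=\Pi+O(\omega)$, where $\Pi=\mN\one_{E_H}+\mN[(f-\one_{E_H})\one_{\R^3\setminus B_a}]$. The second term of $\Pi$ is harmonic in $B_a$ and bounded by $C\delta^{2/3}$. Let $\delta_0$ be small. By \eqref{ell}, $\Pi$ attains its maximum $z$ at a point $\xi_1$ with $|\xi_1|\le C\delta^{1/3}$. Also, $\Pi\le z-c$ outside $B_{a/2}$, while in $B_{a/2}$ it is uniformly concave and has bounded third derivatives. Since $D^2\Pi$ is harmonic in $B_a$, the mean value property gives $-D^2\Pi(\xi_1)=H'+O(\omega)$. Taylor's formula now proves \eqref{W}. To obtain \eqref{Vc}, use the first inequality in \eqref{W} on a large fixed ball, and the second one outside it.
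\end{proof}

\begin{proposition}\label{pstab}
For $H\in\mH$ and $\ve_1>0$ there is $\ve_2>0$ with the following property. If $\mD_H(\theta_0,x_0)\le\ve_2$ for some $\theta_0$, some $x_0\in\Omega_0$ and some normalization, then \eqref{C} holds with $|x_*-x_0|+|H_*-H|\le\ve_1$.
\end{proposition}

\begin{proof}
We apply the preceding lemmas with a compact neighborhood of $\Omega_0$ in place of $\Omega_0$. The parameters are chosen in the following order.

Fix $a$ with $B_{4a}\subset\frac12E_H$, and let $\delta_0$ be given by Lemma \ref{lshape}. Fix $\delta\le\min\{\delta_0,\frac12\}$ such that $\delta^{1/3}/\delta_0$ is small in terms of $H$ and $a$. Let $\ve$ be given by Lemma \ref{lstep}. Fix $\lambda\le\frac12$ such that $\lambda E_H\subset B_{a/2}$ and $C(H,a,H)\lambda\le\ve/2$ in \eqref{Vc}. Finally, $\ve_0=\ve_2^{2/27}$ will be small in terms of all these numbers. We use the notation \eqref{Hj}.

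\emph{Step 1: the core persists.} We construct points $x_j$ such that
\begin{equation}\label{ind}
\mD_H(\theta_j,x_j)\le\delta,\qquad|x_{j}-x_{j-1}|\le C(H,a)\delta^{1/3}R_{j-1}\le\frac{a}{8}R_{j-1}\quad(j\ge1).
\end{equation}
Suppose that $x_0,\dots,x_n$ have been found, and let $x\in B_{aR_n}(x_n)$. For $j\le n$ we have $|x-x_j|\le2aR_j$. Hence \eqref{deep} holds with $L=L(H)$. By \eqref{pot} and \eqref{ell}, we also have $|H_0(x)-H|\le C\ve_0$. Lemma \ref{ltrack} gives
\begin{equation}\label{ind2}
|y(\theta_n,x)|+|H_n(x)-H|\le C\ve_0\qquad\text{for }x\in B_{aR_n}(x_n),
\end{equation}
with $C$ independent of $n$.

We apply Lemma \ref{lshape} to $f=\zeta(\theta_n,x_n+R_n\,\cdot)$ with $\omega=C\ve_0$, and we set $x_{n+1}=x_n+R_n\xi_1$. Then $H'=H_n(x_{n+1})$. If $\ve_0$ is small, \eqref{Vc} and \eqref{ind2} show that hypotheses (b) and (c) of Lemma \ref{lstep} hold at $(\theta_n,x_{n+1})$. So does (a), because $\mu(\theta_n,x_{n+1})\le LR_0$. This proves \eqref{ind} for $j=n+1$. It also shows that
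\begin{equation}\label{ind3}
y(\theta_j)\le-2\quad\text{outside }B_{CR_j}(x_j)\qquad(j\ge1).
\end{equation}

\emph{Step 2: the height and the Hessian converge.} The points $x_j$ tend to a limit $x_*$, and $|x_*-x_j|\le2C(H,a)\delta^{1/3}R_j\le aR_j/4$. Thus \eqref{ind2} holds at $x_*$ for every $n$. Let $y_*=\lim_{\theta\to0}\max_{\bar\Omega}y(\theta)$, so that $|y_*|\le C\ve_0$. The compact sets $\{y(\theta)\ge y_*\}$ are non-empty and nested. By \eqref{ind3}, their intersection is $\{x_*\}$. Hence $y(\theta,x_*)\to y_*$.

We change the normalization so that $y_*=0$. This multiplies $\zeta$, $Z$ and the $\theta_j$ by a factor $1+O(\ve_0)$. In the new normalization, with $f_j=\zeta(\theta_j,x_*+R_j\,\cdot)$, the choice of $\delta$ ensures that
\[
y(\theta_j)\ge-1\ \text{ in }B_{2aR_j}(x_*),\qquad\mu(\theta_j,x_*)\le2LR_j,\qquad\|f_j-\one_{E_H}\|_1\le\delta_0 .
\]
As before, Lemma \ref{ltrack} gives $|H_j(x_*)-H|\le C\ve_0$. By Lemma \ref{lflat}, $f_j\to1$ uniformly in $B_a$. We may therefore apply Lemma \ref{ltrack} starting from a large index, with an arbitrarily small constant in place of $\ve_0$. It follows that $H_j(x_*)$ converges to some $H_*$, and $|H_*-H|\le C\ve_0$. Since $\operatorname{tr}H_j(x_*)=(f_j*\chi_{a/8})(0)\to1$, we have $H_*\in\mH$.

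\emph{Step 3: the shape converges.} We apply Lemma \ref{lshape} to $f_j$, now with $\omega\to0$ as $j\to\infty$. By \eqref{key} with $\theta'=0$,
\[
Z(\theta_j,x)-Z(\theta_j,x_*)\le\frac1m\int_0^{\theta_j}\big(y(\vartheta,x)-y(\vartheta,x_*)\big)\rd\vartheta+o(R_j^2)\le o(R_j^2)\quad\text{in }\Omega .
\]
In view of \eqref{W}, this forces $\xi_1\to0$, and then $H'\to H_*$. The functions $\mN f_j$ are uniformly Lipschitz continuous. Hence \eqref{Vc} remains true, up to an error $o(1)\lambda^{-2}$, when $\xi_1$ is replaced by $0$.

Let $\delta'>0$. If $\lambda_1$ is small enough, the hypotheses of Lemma \ref{lstep} for $H_*$ and $\delta'$ thus hold at $(\theta_j,x_*)$, for all large $j$ and all ratios $\lambda'\in[\lambda\lambda_1,\lambda_1]$. The times $\lambda'^3\theta_j$ cover a right neighborhood of $0$, and $\mD_{H_*}(\cdot,x_*)\le\delta'$ there. This proves \eqref{C}.
\end{proof}

\subsection{Return to the original variables}

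\begin{proposition}\label{prate}
Assume \eqref{C}. Let $E=E_{H_*}$ and $k=\frac23mc_{H_*}$. Then, as $t\to\infty$,
\begin{equation}\label{rate}
R\Lambda\to k,\qquad\frac{\Lambda}{\log t}\to1,\qquad\sup_{x\in\Omega}\Big|Ry(x)+k-k\,h_E\Big(\frac{x-x_*}R\Big)\Big|\to0 .
\end{equation}
Moreover, $\mE=kE$ has capacity $m$, and \eqref{vlim} and \eqref{ulim} hold.
\end{proposition}

\begin{proof}
Let $\Xi(\kappa,\xi)=\mN\one_{\kappa^{1/3}E}(\xi)=\kappa^{2/3}\mN\one_E(\kappa^{-1/3}\xi)$. By \eqref{C}, \eqref{pot} and \eqref{key}, for fixed $0<\kappa_1<\kappa_2$ we have
\begin{equation}\label{avg}
\frac Rm\int_{\kappa_1}^{\kappa_2}\big(\Lambda(\kappa\theta)+y(\kappa\theta,x_*+R\xi)\big)\rd\kappa=\Xi(\kappa_2,\xi)-\Xi(\kappa_1,\xi)+o(1),
\end{equation}
uniformly for $x_*+R\xi\in\Omega$. Now $\partial_\kappa\Xi=\kappa^{-1/3}\Theta(\kappa^{-1/3}\xi)$ with $\Theta=\frac23\mN\one_E-\frac13\xi\cdot\nabla\mN\one_E$. The function $\Theta$ is continuous, equals $k/m$ in $E$, is harmonic outside $E$, and behaves like $(4\pi|\xi|)^{-1}$ at infinity. Hence $\Theta=(k/m)h_E$ and $\operatorname{cap}E=m/k$, that is, $\operatorname{cap}\mE=m$.

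At $\xi=0$ the term $y$ in \eqref{avg} is bounded. Since $\Lambda$ is monotone, short intervals $[\kappa_1,1]$ and $[1,\kappa_2]$ give $R\Lambda\to k$. We then subtract the contribution of $\Lambda$ from \eqref{avg} and use the monotonicity of $y$ in the same way. This gives the third limit in \eqref{rate}.

By \eqref{clock}, for each $\kappa>1$ and small $\theta$,
\[
c(\kappa-1)\theta\,e^{\Lambda(\kappa\theta)}\le t\le C\theta(0)\,e^{\Lambda(\theta)} .
\]
Since $\Lambda(\theta)\sim k\theta^{-1/3}$, it follows that $\log t\sim\Lambda$.

Now \eqref{vlim} follows from \eqref{rate} and $v=\Lambda+y+\psi$, and the same limit holds for $U$. Taking its Laplacian gives \eqref{ulim} in the sense of distributions. Both sides of \eqref{ulim} are positive measures of mass $m$, so the convergence is narrow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
(i) The asymptotics are given by Proposition \ref{prate}. Fix a datum in $\mO$, and choose $K_0$ such that \eqref{K0} holds in a neighborhood of it. By \eqref{C}, there is a time $t_0$ at which $\mD_{H_*}(\cdot,x_*)$ is less than the number $\ve_2$ of Proposition \ref{pstab}. For nearby data, normalized to have the same $\Lambda(t_0)$, this remains true by Proposition \ref{prop0}. Hence $\mO$ is open and $(x_*,H_*)$ is continuous on $\mO$. So is $\mE$.

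(ii) For these data, $m$ and $\eta(0)$ do not depend on $\nu$. Moreover, for small $\nu$,
\[
\mF(u^{in},v^{in})=\int_\Omega\Big(u^{in}\log u^{in}-\frac12u^{in}w(0)\Big)\rd x+\frac12\|\eta(0)\|_{H^1}^2\le C|\log\nu|-\frac c\nu .
\]
Thus \eqref{K0} holds uniformly in $\nu$.

At $t=0$, $U$ is the sum of $\nu^{-1}\mN\phi((x-x_0)/\nu)$ and a uniformly Lipschitz function. We normalize by $\Lambda(0)=U(0,x_0)$. In the variable $\xi=\nu^{-3/2}(x-x_0)$, we then have at $t=0$
\[
y\to-Q_M\ \text{ locally uniformly},\qquad y\le-c\min\{|\xi|^2,\nu^{-1}\}+C\nu^{3/2}|\xi| .
\]
Consequently, for $\theta=\theta(0)$, we have $\max y\to0$, and $R\nu^{-3/2}$ has a positive limit. Furthermore, $\zeta(\theta,x_0+R\,\cdot)$ tends to $f=e^{-\alpha Q_M}$ for some $\alpha>0$, locally uniformly and in $L^1((1+|\xi|)\rd\xi)$. By \eqref{pot}, the potentials converge uniformly.

Let $E_H$ be the dilate of $\{Q_M\le1\}$ of unit volume. Then $f=\int_0^1\one_{\{f\ge s\}}\rd s$ is a superposition of indicator functions of dilates of $E_H$. By \eqref{ell}, $\mN f(0)-\mN f\ge c\min\{|\xi|^2,1\}$, and $\lambda^{-2}(\mN f(0)-\mN f(\lambda\,\cdot))\to Q_H$ locally uniformly as $\lambda\to0$. Given $\delta>0$, Lemma \ref{lstep} therefore applies if first $\lambda$ and then $\nu$ is small. It yields $\mD_H(\lambda^3\theta,x_0)\le\delta$, and Proposition \ref{pstab} proves (ii).

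(iii) Let the prescribed point be $x^\circ$. Let the prescribed ellipsoid have capacity $m$ and be a dilate of $\{Q_{M^\circ}\le1\}$, where $M^\circ\in\mH$. Let $(x_0,M)$ range over a small closed ball in $\Omega\times\mH$ centered at $(x^\circ,M^\circ)$. We apply (ii) with a fixed $(u^b,v^b)$ of mass $m/2$, and with $\phi$ the convolution of $\frac m2\one_{E_M}$ with a fixed, narrow, non-negative radial mollifier. By \eqref{ell}, this $\phi$ is admissible, and $-D^2\mN\phi(0)=\frac m2M$.

The proof of (ii) applies equally when $(x_0,M)$ runs through a convergent sequence as $\nu\to0$. Its conclusion is thus uniform on the ball. Write the resulting ellipsoid as a dilate of $\{Q_{M_*}\le1\}$ with $M_*\in\mH$. By (i) and (ii), for small $\nu$ the map $(x_0,M)\mapsto(x_*,M_*)$ is continuous and uniformly close to the identity. By Brouwer's theorem it attains the value $(x^\circ,M^\circ)$.
\end{proof}

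\section{Radially symmetric solutions}
In this section $\Omega=B_\ell(0)$ and the solution is radial. We put $r=|x|$ and
\[
Y=y-\frac{\bar u}6r^2,\qquad z=e^Y,\qquad\beta=b\,e^{-\bar ur^2/6},\qquad\mm(r)=\int_{B_r}u\,\rd x .
\]
Then $c\theta\le\int_\Omega z\,\rd x\le\theta$, and
\begin{equation}\label{rad}
-\Delta Y=u,\qquad\partial_rY=-\frac{\mm}{4\pi r^2},\qquad\partial_\theta z=\frac\beta m\,u .
\end{equation}
In particular, $Y$ is non-increasing in $r$, and $|U|\le C/r$.

\subsection{Formation of the core}

\begin{lemma}\label{ltrap}
There is $I_*$, depending only on $m$, $\ell$ and a bound for $\sup_{t\ge t_0}\|\psi\|_\infty$, such that $\int_\Omega e^{U(t_0)}\rd x\ge I_*$ implies \eqref{C}.
\end{lemma}

\begin{proof}
We work at times $t\ge t_0$, and constants depend only on the quantities listed. Call a pair $(\theta,r)$ \emph{good} if $z(\theta,r)r^{5/2}\ge\theta$. We have $\int_{B_s}z\le8\pi s^{1/2}\max_{r\le s}z(r)r^{5/2}$, and $z$ is radially non-increasing. Hence there is a small $s_0>0$ such that
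\begin{equation}\label{good}
s\le s_0,\quad\int_{B_s}z(\theta)\ge\frac12\int_\Omega z(\theta)\quad\Longrightarrow\quad(\theta,r)\text{ is good for some }r\le\frac s4 .
\end{equation}
Since $U\le C/r$, the premise of \eqref{good} holds at time $t_0$ with $s=s_0$, provided that $I_*$ is large.

Let $(\theta,r)$ be good with $r\le s_0$, and put $k=Y(\theta,r)$. Since $Y(\vartheta,r/2)\to-\infty$ as $\vartheta\to0$, there is $\theta'<\theta$ with
\begin{equation}\label{t1}
Y(\theta',r/2)=k-1 .
\end{equation}
Let $s\in\{r/2,r\}$ and $K=k-Y(\theta',s)$. Then $(k-Y)_+\le K$ in $[\theta',\theta]\times B_s$. By \eqref{rad} and Kato's inequality, $\partial_\theta\min\{z,e^k\}\le C\Delta(k-Y)_+$. We test this with a cut-off function in $B_s$ and integrate over $[\theta',\theta]$, to find
\[
s^{-3}\int_{B_{3s/4}}\big(1-e^{Y(\theta')-k}\big)_+\rd x\le CK\theta e^{-k}s^{-2}\le CKr^{1/2}.
\]
For $s=r/2$ we have $K=1$. For $s=r$, the integrand is at least $1-e^{-1}$ outside $B_{r/2}$. If $s_0$ is small, the two cases give
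\begin{equation}\label{t2}
Y(\theta',r/4)\ge k-Cr^{1/2},\qquad Y(\theta',r)\le k-cr^{-1/2}.
\end{equation}
By \eqref{t1} and \eqref{t2}, and again for small $s_0$, the premise of \eqref{good} holds at $\theta'$ with $s=r$.

Iterating, we obtain good pairs $(\theta_j,r_j)$ with $r_{j+1}\le r_j/4$, whose levels satisfy $k_{j+1}\ge k_j-Cr_j^{1/2}$. As $k_j\le Y(\theta_j,0)\le Y(\theta_0,0)$, the levels are bounded. It follows that $\theta_j\to0$ and that $Y(\theta,0)$ has a finite limit as $\theta\to0$. We normalize this limit to be $0$. By \eqref{t2}, also $\max y(\theta)\to0$.

Let $Y_j(\xi)=Y(\theta_{j+1},r_j\xi/2)$. By \eqref{t1} and Lemma \ref{lflat}, $Y_j\to0$ locally uniformly in $B_1$, while $Y_j\le-1+o(1)$ on $\partial B_1$. Since $-r^2\partial_rY$ is non-decreasing in $r$, this implies that $Y_j\to-\infty$ for $|\xi|>1$. With the second bound in \eqref{t2}, we get $e^{Y_j}\to\one_{B_1}$ in $L^1((1+|\xi|)\rd\xi)$. Therefore $\mD_H(\theta_j,0)\to0$ for $H=\frac13\mathrm{Id}$, and Proposition \ref{pstab} applies.
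\end{proof}

\subsection{Profile of the shell}
We now assume \eqref{C}, and we let constants depend on the solution. By symmetry, $x_*=0$ and $\mE$ is the ball of radius $m/4\pi$. Put
\begin{equation}\label{sig}
\varrho=\Big(\frac{3\theta}{4\pi}\Big)^{1/3}\sim\frac m{4\pi\log t},\qquad\sigma=\frac m{4\pi\varrho^2}\sim\frac{4\pi(\log t)^2}m .
\end{equation}
By \eqref{C}, \eqref{rate} and radial monotonicity, for every $\kappa\in(0,1)$ we have
\begin{equation}\label{macro}
\|Y\|_{L^\infty(B_{\kappa\varrho})}\to0,\qquad z\le e^{-c(\kappa)/\varrho}\ \text{ outside }B_{\varrho/\kappa}\text{ for small }\theta .
\end{equation}

\begin{lemma}\label{lbeta}
As $t\to\infty$, $\|\beta-1\|_{L^\infty(B_{2\varrho})}+\int_\Omega|\beta-1|u\,\rd x\to0$.
\end{lemma}

\begin{proof}
Since $u\rightharpoonup m\delta_0$ and $\psi$ is bounded, it suffices to show that $\limsup_{t\to\infty}\operatorname{osc}_{B_s}\psi$ tends to zero as $s\to0$. The function $\mA^{-1}g_0$ is uniformly Lipschitz continuous. By Lemma \ref{lpsi}, we therefore only need to consider $g_0$, for $\tau>0$.

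Once half of the mass lies in $B_s$, we have $v\ge c/s-C$ in $B_s$. Given $K$, it follows that $v\ge K$ in a fixed ball for all large $t$. In that ball, $g_0-g_K$ is a bounded solution of $\mL g=0$, so it is uniformly Lipschitz continuous near the origin. Since $0\le g_K\le(K+1)e^{-K}$ and $K$ is arbitrary, the claim follows.
\end{proof}

For large $t$, let $r_*(t)$ be the radius at which $z=\frac12$. By \eqref{macro}, $r_*\sim\varrho$. We use the inner variable $\xi=\sigma(r-r_*)\in\R$.

\begin{lemma}\label{lwave}
As $t\to\infty$, $\ \sup_{0\le r\le\ell}\big|\mm/m-e^\xi/(1+e^\xi)\big|\to0$.
\end{lemma}

\begin{proof}
We compare $z$ with functions of $X(\theta,r)=\int_{\Omega\setminus B_r}z\,\rd x$. Fix a small $\ve>0$, and then $\delta>0$ with $\delta/\ve$ small. Let $\theta_1$ be small in terms of both. We freeze $\varrho$ and $\sigma$ at $\theta_1$ and put $\omega=(4\pi\varrho^2)^2/m=o(\theta_1)$. For $\theta\in[\theta_1,(1+\delta)\theta_1]$ define
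\[
\Phi_\pm=(1\pm\ve)\Big(1-\exp\Big(-\frac{X\pm X_0(\theta)}\omega\Big)\Big),\qquad X_0(\theta)=\ve\omega+\frac\ve2(\theta-\theta_1).
\]
We claim that $\Phi_-<z<\Phi_+$. At $\theta=(1+\delta)\theta_1$ we have $X_0\ge\ve\delta\theta_1/2$. There the claim holds because, by \eqref{macro}, $z\le1+\ve/2$ everywhere and $X=o(\theta_1)$ where $z<1-\ve$.

Suppose that the claim fails. Consider the largest $\theta$ at which $z=\Phi$ for some $r$, where $\Phi$ is $\Phi_-$ or $\Phi_+$. In the first case, $z<1-\ve$ and $X\ge\ve\omega$. In the second case, $1-e^{-\ve}\le z\le1+\ve/2$, and hence $X\le C(\ve)\omega$. In both cases \eqref{macro} shows that $|r/\varrho-1|\le2\delta$. In particular, $0<r<\ell$.

Let $\Phi'>0$ denote the derivative with respect to $X$. We have $\Phi''=-\Phi'/\omega$ and
\[
\partial_r(z-\Phi)=\frac z{4\pi r^2}\big[(4\pi r^2)^2\Phi'-\mm\big].
\]
At the contact point the bracket vanishes, and $\omega\Phi'=1\pm\ve-z$. Thus
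\[
1-\frac\mm m=z\mp\ve+O(\delta).
\]
The $r$-derivative of the bracket equals $4\pi r^2\big[\Phi'\big(16\pi r+m(r/\varrho)^4z\big)-u\big]$. It is non-negative for $\Phi_-$ and non-positive for $\Phi_+$. Hence $\pm(u/m-\Phi'z)\ge-C\delta\Phi'$. By Lemma \ref{lbeta}, $\beta=1+o(1)$ at this point, and $\partial_\theta X=1-\mm/m+o(1)$. We conclude that
\[
\pm\partial_\theta(z-\Phi_\pm)=\pm\Big(\frac{\beta u}m-\Phi'\partial_\theta X\Big)-\frac\ve2\Phi'\ge\Big(\frac\ve2-C\delta\Big)\Phi'>0,
\]
where $C$ does not depend on $\ve$. This is impossible, since $\pm(z-\Phi_\pm)<0$ for larger $\theta$. The claim is proved.

Taking $\theta=\theta_1$ and letting $\ve\to0$, we see that $\hat X=X/\omega$ satisfies $z=1-e^{-\hat X}+o(1)$, uniformly in $r$ as $t\to\infty$. Moreover, $\partial_\xi\hat X=-(r/\varrho)^2z$, and $\hat X\to\log2$ at $\xi=0$. Solving the limiting differential equation, we find $\hat X\to\log(1+e^{-\xi})$ and $Y\to-\log(1+e^\xi)$, locally uniformly in $\xi$. Finally, $\partial_\xi Y=-(\varrho/r)^2\mm/m$, where $\mm/m$ is non-decreasing with values in $[0,1]$. Therefore $\mm/m\to e^\xi/(1+e^\xi)$ pointwise, and hence uniformly.
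\end{proof}

\begin{lemma}\label{lreg}
There is $\alpha\in(0,1)$ such that, for large $t$,
\[
\|u(t)\|_\infty+\sigma^{-\alpha}[u(t)]_{C^\alpha(\bar\Omega)}\le C\sigma^2,\qquad\|u(t)\|_{L^\infty(B_{\varrho/4})}=o(\sigma^2).
\]
\end{lemma}

\begin{proof}
Let $S(t)=\max\{\sigma(t)^2,\sup_{s\le t}\|u(s)\|_\infty\}$. Fix a large $t$, and write $S$, $\sigma$, $\varrho$ for the values at $t$. Put $d=S^{-1/2}$ and $J=\{s\le t:\theta(s)\le2\theta(t)\}$.

We first show that $|\nabla v|\le C/d$ in $J\times\Omega$. For $r\ge\varrho/4$, \eqref{rad} gives $|\partial_rY|\le C\sigma$. For $r\le\varrho/4$, $Y$ is bounded in $B_{2r}$. Hence $\mm\le C\min\{r,Sr^3\}$ there, and $|\partial_rY|\le C\sqrt S$. Next, $\nabla(w-U)$ is bounded, because $w-U$ is radial and $|\Delta(w-U)|\le C/r$. If $\tau>0$, we have $0\le g_0\le1$ and $0\le\mL g_0\le S$. Duhamel's formula on a time interval of length $1/S$ then gives $|\nabla g_0|\le C\sqrt S$. The remaining terms in \eqref{dec} have bounded gradients.

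Fix $x\in\bar\Omega$, and introduce a local time $t'$ by $\rd t'=e^{-v(s,x)}\rd s$. Since $v\le\Lambda+C$, \eqref{clock} shows that $J$ has length at least $c\,\theta(t)\ge d^2$ in this time. In $\Omega\cap B_d(x)$, equation \eqref{ks1} becomes
\[
\partial_{t'}u=\nabla\cdot\big(\tilde a(\nabla u-u\nabla v)\big),\qquad\tilde a=e^{v(s,x)-v(s,\cdot)}\in[c,C],
\]
with no flux through $\partial\Omega$. After rescaling by $d$, the coefficients are uniformly bounded. The De Giorgi--Nash--Moser estimates \cite[Chapter VI]{Lie} yield
\begin{equation}\label{dg}
u(t,x)+d^\alpha[u(t)]_{C^\alpha(\Omega\cap B_{d/2}(x))}\le Cd^{-3}\sup_J\int_{\Omega\cap B_d(x)}u .
\end{equation}

If $|x|\ge\varrho/4$, the last integral is at most $Cm(d/\varrho)^2\le C\sigma d^2$, by radial symmetry. If $|x|\le\varrho/4$, it is $o(d)$, because $u=-\Delta Y$ and $Y=o(1)$ in $B_{2d}(x)$. Hence $\|u(t)\|_\infty\le C\sigma\sqrt S+o(S)\le\frac12S+C\sigma^2$ for large $t$. Since $S$ and $\sigma$ are non-decreasing in $t$, we infer that $\sigma^2\le S\le C\sigma^2$. Both assertions now follow from \eqref{dg}.
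\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
If the datum lies in $\mO$, then \eqref{vlim} implies \eqref{crit}. The converse follows from Lemmas \ref{lpsi} and \ref{ltrap}. By Lemma \ref{lpsi}, for large $t_0$ the threshold $I_*$ can be chosen to depend only on $m$, $\tau$ and $\ell$. By \eqref{ener} and \eqref{jensen}, $\int_\Omega e^{v(t_0)}\rd x\ge m\exp(-\mF(u^{in},v^{in})/m)$. This proves the entropy criterion.

It remains to prove \eqref{prof}. Let $p(\xi)=e^\xi/(1+e^\xi)^2=\frac14\operatorname{sech}^2(\xi/2)$. In $B_{\varrho/4}$, both $\sigma^{-2}u$ and $p$ tend to zero uniformly. For $r\ge\varrho/4$ we have
\[
\sigma^{-2}u=\Big(\frac\varrho r\Big)^2\partial_\xi\frac\mm m .
\]
The first factor is bounded, and it tends to $1$ for bounded $\xi$. By Lemma \ref{lwave}, the means of $\sigma^{-2}u-p$ over $\xi$-intervals of any fixed length tend to zero uniformly. By Lemma \ref{lreg}, these functions are equicontinuous in $\xi$. Therefore $\|\sigma^{-2}u-p\|_\infty\to0$. In view of \eqref{sig}, this is \eqref{prof}.
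\end{proof}

\end{document}
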